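\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ddb}{\ii\partial\overline\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nd}{nd}

\title[Hodge--Riemann relations for nef classes]
{The mixed Hodge--Riemann bilinear relations\\ for nef classes on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient numerical condition for nef classes on a compact K\"ahler manifold to satisfy the mixed Hodge--Riemann bilinear relations up to a given bidegree. The kernel of any product of nef classes comes from the subvarieties that violate this condition.
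\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The Khovanskii--Teissier inequalities pass from K\"ahler classes to their limits, the nef classes, by continuity. Their equality cases do not, and neither do the hard Lefschetz theorem and the Hodge--Riemann relations. Shenfeld and van Handel \cite{SvH} determined the equality cases of the Aleksandrov--Fenchel inequality for polytopes, and asked for the counterpart in algebraic geometry. This amounts to finding the kernel of a product of nef classes in bidegree $(1,1)$. We study that kernel in every bidegree, on every compact K\"ahler manifold.

Let $X$ be a compact K\"ahler manifold of dimension $n$. All manifolds are connected. A \emph{subvariety} is an irreducible closed analytic subset $V\subset X$, possibly $X$ itself. We write $[V]$ for its class and $\nu_V:\widetilde V\to X$ for a K\"ahler desingularization of $V$. The numerical dimension $\nd(\alpha)$ of a nef class $\alpha$ is the largest $d$ with $\alpha^d\ne0$. Given nef classes $\alpha_1,\dots,\alpha_m$ and $I\subset\{1,\dots,m\}$, we put
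\[
\Omega:=\alpha_1\cdots\alpha_m,\qquad \Omega_I:=\prod_{j\in I}\alpha_j,\qquad \alpha_I:=\sum_{j\in I}\alpha_j .
\]
Let $\eps_{p,q}:=\ii^{p-q}(-1)^{(p+q)(p+q-1)/2}$. Suppose that $m=n-p-q$, and let $\beta$ be one more nef class. The pair $(\Omega,\beta)$ satisfies the \emph{Hodge--Riemann relations in bidegree $(p,q)$} if the Hermitian form
\[
Q(x,y):=\eps_{p,q}\int_X x\,\overline y\,\Omega
\]
is positive definite on
\[
P^{p,q}(\Omega,\beta):=\{x\in H^{p,q}(X):\ \Omega\beta x=0\}.
\]

Our starting point is the theorem of Dinh and Nguy\^en \cite{DN}, which followed work of Gromov \cite{Gr} and Timorin \cite{Ti}. Cattani \cite{Ca} gave a second proof.

\begin{theorem}[Dinh--Nguy\^en]\label{DN}
If $\alpha_1,\dots,\alpha_{n-p-q}$ and $\beta$ are K\"ahler classes, then $(\Omega,\beta)$ satisfies the Hodge--Riemann relations in bidegree $(p,q)$.
\end{theorem}

This leads to the following question, raised in \cite{HX1}.

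\smallskip
\emph{For which nef classes does Theorem \ref{DN} remain true?}
\smallskip

Hu and Xiao \cite{HX1} answered it on complex tori. Sufficient conditions in terms of smooth semi-positive representatives are given in \cite{Xi,HX1}. The role of subvarieties was discovered in \cite{dCM1}.

\begin{theorem}[de Cataldo--Migliorini]\label{dCM}
Let $X$ be projective and let $\alpha$ be the class of a semiample line bundle. Then $\alpha$ satisfies the hard Lefschetz theorem if and only if $\alpha^{n-2c}[V]\neq0$ for every subvariety $V$ of codimension $c\le n/2$. In that case it also satisfies the Hodge--Riemann relations.
\end{theorem}

Hu, Shang and Xiao \cite{HSX} proved a mixed version. Hu \cite{Hu} refined it to a criterion below a given degree and computed the kernel in the first degree where the criterion fails. These results concern semiample line bundles on projective manifolds. For general nef classes, Li and Zheng \cite{LZ} and Hu \cite{Hu} reduced the mixed Lefschetz property to Lefschetz properties of the sums $\alpha_I$. In bidegree $(1,1)$, after partial results in \cite{HX2}, Hu \cite{Hu} obtained the following description.

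\begin{theorem}[Hu]\label{Hu}
Let $X$ be projective. Let $\alpha_1,\dots,\alpha_{n-2}$ be nef classes with $\nd(\alpha_I)\ge|I|+2$ for all $I\ne\varnothing$. Then the kernel of $\Omega$ on $H^{1,1}(X,\R)$ is spanned by the classes of the prime divisors $D$ with $\Omega[D]=0$.
\end{theorem}

Our results need neither projectivity nor semiampleness, and they hold in all bidegrees.

\begin{thmA}
Let $X$ be a compact K\"ahler manifold of dimension $n$. Let $p,q\ge0$ with $m:=n-p-q\ge0$, let $\alpha_1,\dots,\alpha_{m+1}$ be nef classes, and put $\Omega:=\alpha_1\cdots\alpha_m$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] For $1\le j\le m+1$ and every subvariety $V$ of codimension $c\le\min(p,q)$,
\begin{equation}\label{cond}
\Omega\,\alpha_j^{\,p+q-2c}\,[V]\neq0 .
\end{equation}
\item[\rm(b)] For $1\le j\le m+1$, $0\le p'\le p$ and $0\le q'\le q$, the pair $(\Omega\alpha_j^{\,p+q-p'-q'},\alpha_j)$ satisfies the Hodge--Riemann relations in bidegree $(p',q')$.
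\end{enumerate}
In particular, {\rm(a)} implies that $Q$ is positive definite on $P^{p,q}(\Omega,\alpha_{m+1})$.
\end{thmA}

K\"ahler classes always satisfy (a). The lower bidegrees are needed for the converse, since $H^{p,q}(X)$ may be zero. The hard Lefschetz theorem and the Lefschetz decomposition extend in the same way.

\begin{thmB}
In the setting of Theorem A, assume that \eqref{cond} holds for $1\le j\le m$ and all $V$ of codimension $c\le\min(p,q)$. Then multiplication by $\Omega$ is an isomorphism $H^{p,q}(X)\to H^{n-q,n-p}(X)$. If the assumption also holds for $j=m+1$, then
\[
H^{p,q}(X)=P^{p,q}(\Omega,\alpha_{m+1})\oplus\alpha_{m+1}H^{p-1,q-1}(X).
\]
\end{thmB}

Taking all the $\alpha_j$ equal, we see that \emph{Theorem \ref{dCM} holds for every nef class on every compact K\"ahler manifold.}

Both theorems follow from a formula for the kernel, in which the number $m\ge1$ of classes is arbitrary. Call a subvariety $V$ of codimension $c$ \emph{degenerate in bidegree $(p,q)$} if $c\le\min(p,q)$ and \eqref{cond} fails for some $j\le m$.

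\begin{thmC}
Let $\alpha_1,\dots,\alpha_m$ be any nef classes on a compact K\"ahler manifold $X$. For all $p,q\ge0$,
\[
\Ker\big(\Omega\,|\,H^{p,q}(X)\big)=\sum_V(\nu_V)_*\Ker\big(\nu_V^*\Omega\,|\,H^{p-c,q-c}(\widetilde V)\big),
\]
where $V$ runs over the subvarieties that are degenerate in bidegree $(p,q)$ and $c$ is the codimension of $V$.
\end{thmC}

For instance, suppose that $p=q$ and that no subvariety of codimension less than $p$ is degenerate. Then the kernel is spanned by the classes of the subvarieties $V$ of codimension $p$ with $\Omega[V]=0$.

Here is the plan of the paper. The difficulty is to produce subvarieties from a class that need not be big or rational. In Section 2 we obtain them as the singularities of a current satisfying a trace inequality. Comparing this inequality with the Hodge--Riemann relations on a resolution of the singular set, we control the weight filtration of a nef class. This filtration replaces the perverse filtration, with which it agrees in the semiample case \cite{dCM2}. The main new step is Proposition \ref{key}. Section 3 proves the three theorems. Section 4 treats two conjectures of Hu and Xiao \cite{HX2}. We prove the first, which is Theorem \ref{Hu} for K\"ahler manifolds. The second extends it to the case where $X$ itself is degenerate, a case in which Theorem C gives no information. We show that it is false.

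\section{Preparatory results}

For a positive definite $(1,1)$-form $\chi$ and a semi-positive $(1,1)$-form $\theta$, put $\tr_\chi\theta:=n\,\theta\wedge\chi^{n-1}/\chi^n$. As a function of $\chi$, this is convex, non-increasing and homogeneous of degree $-1$. Moreover $\tr_\chi\theta\le C$ implies $\theta\le C\chi$.

The first two propositions belong to the theory of the $J$-equation. That Demailly's Bergman approximation \cite{De1} preserves bounds on this trace was shown by J.~Liu \cite{Liu}, and Proposition \ref{trace} is close to his comparison of analytic and birational thresholds. We prove the statements in the form we need.

\begin{prop}\label{bergman}
Let $B\subset\C^n$ be a ball and $\omega_0:=\ddb|w|^2$. Let $u$ be a plurisubharmonic function near $\overline B$ which is the decreasing limit of smooth strictly plurisubharmonic functions $u_\nu$ with $\tr_{\ddb u_\nu}\omega_0\le c$. Put $K:=\sum|f_l|^2$, where $(f_l)$ is an orthonormal basis of the holomorphic functions in $L^2(B,e^{-u})$. Then, wherever $K>0$, the form $\ddb\log K$ is positive definite and $\tr_{\ddb\log K}\omega_0\le c$.
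\end{prop}

\begin{proof}
Let $K(z)>0$. Choose the basis so that $f_l(z)=0$ for $l\ge1$. The Levi form of $\log K$ at $z$ is then
\[
g(\xi)=|f_0(z)|^{-2}\sum_{l\ge1}|df_l(z)\xi|^2 .
\]
Put $v_j:=\overline{(w_j-z_j)}\,f_0$. Expanding $(w_j-z_j)f_0$ in the basis and using the Cauchy--Schwarz inequality, we get $|\xi_j|^2\le\Vert v_j\Vert^2g(\xi)$. So $g$ is positive definite, and the $j$-th diagonal entry of its inverse is at most $\Vert v_j\Vert^2$.

For every holomorphic $f\in L^2(B,e^{-u})$ we have $\langle f,v_j\rangle=\langle(w_j-z_j)f,f_0\rangle=0$. Hence $v_j$ is the solution of least norm of $\overline\partial v=f_0\,d\overline w_j$. H\"ormander's estimate \cite[Ch.~VIII, Th.~6.1]{De2} gives solutions $v_{j,\nu}$ of these equations with
\[
\sum_j\int_B|v_{j,\nu}|^2e^{-u_\nu}\le\int_B|f_0|^2\,(\tr_{\ddb u_\nu}\omega_0)\,e^{-u_\nu}\le c .
\]
Passing to weak limits and using monotone convergence, we obtain $\sum\Vert v_j\Vert^2\le c$.
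\end{proof}

\begin{prop}\label{trace}
Let $\omega,\chi$ be K\"ahler forms on $X$, with $n\ge1$, and let
\[
C>c:=n\int_X\omega\wedge\chi^{n-1}\Big/\int_X\chi^n .
\]
There are a modification $\pi:Y\to X$ with $Y$ smooth, a K\"ahler form $\eta$ on $Y$, finitely many smooth hypersurfaces $E_r\subset Y$ and numbers $\lambda_r\ge0$ such that
\[
\pi^*[\chi]=[\eta]+\sum\lambda_r[E_r]\qquad\text{and}\qquad\tr_\eta\pi^*\omega\le C .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a weak solution.} We combine the Hahn--Banach theorem with Yau's theorem, as Chiose \cite{Ch} and Popovici \cite{Po} did for bigness. Fix a volume form $dV$. Let $\mathcal C\subset L^1(X,\R)$ be the convex set of functions $f$ such that $f\ge\tr_{\chi'}\omega$ for some K\"ahler form $\chi'\in[\chi]$. We claim that the constant $c$ lies in the closure of $\mathcal C$.

If not, there is $g\in L^\infty$ with $\inf_{f\in\mathcal C}\int fg>c\int g$. Since $\mathcal C$ is stable under adding non-negative functions, $g\ge0$, and we may assume $\int g=1$. Let $g'>0$ be smooth with $\int g'=1$. By \cite{Ya} there is a K\"ahler form $\chi'\in[\chi]$ with $\chi'^n$ a constant multiple of $g'dV$. Then $\int g'\tr_{\chi'}\omega=c$. For $0<t<1$, the function $f:=\tr_{(1-t)\chi'+t\chi}\omega$ is bounded both by $(1-t)^{-1}\tr_{\chi'}\omega$ and by $t^{-1}\tr_\chi\omega$. Therefore
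\[
\int fg\le\frac{c}{1-t}+\frac1t\,\Vert\tr_\chi\omega\Vert_{\infty}\,\Vert g-g'\Vert_{L^1}.
\]
Taking $t$ small and then $g'$ close to $g$ gives a contradiction.

So there are K\"ahler forms $\chi_\nu=\chi+\ddb\varphi_\nu$ with $\sup\varphi_\nu=0$ and $(\tr_{\chi_\nu}\omega-c)^+\to0$ in $L^1$. After extraction, $\varphi_\nu$ converges in $L^1$ to a $\chi$-plurisubharmonic function $\varphi$.

\smallskip
\emph{Step 2: local approximation.} Fix $0<\delta<1$ with $c':=c(1+\delta)/(1-\delta)<C$. Choose finitely many coordinate balls $B_j''\Subset B_j'\Subset B_j$ such that the $B''_j$ cover $X$ and, near $\overline B_j$, we have $\chi=\ddb h_j$ and $\omega_j\le\omega\le(1+\delta)\omega_j$. Here $\omega_j$ is the Euclidean form of the chart. Put $u_j:=h_j+\varphi$. For a radial mollifier $\rho$, Jensen's inequality gives $\tr_{\chi_\nu*\rho}\omega_j\le(\tr_{\chi_\nu}\omega)*\rho$. Letting $\nu\to\infty$, we see that $u_j*\rho$ is strictly plurisubharmonic and $\tr_{\ddb(u_j*\rho)}\omega_j\le c$.

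For $s>0$, let $K_j$ be the function of Proposition \ref{bergman} for the weight $su_j$ on $B_j$, and put $\psi_j:=s^{-1}\log K_j-h_j$. Then
\begin{equation}\label{loc}
\tr_{\chi+\ddb\psi_j}\omega\le(1+\delta)c\qquad\text{on }\{K_j>0\}.
\end{equation}
As in \cite{De1}, there is a constant $A$, independent of $s$, such that
\begin{equation}\label{comp}
\psi_j\le\psi_k+A/s\qquad\text{on }\overline{B_j'}\cap\overline{B_k'}.
\end{equation}
Indeed, it suffices to work on balls $U'\Subset U\Subset B_j\cap B_k$. On $U$ write $h_k-h_j=2\operatorname{Re}g$ with $g$ holomorphic. Let $\tau$ be a cut-off function on $U$ equal to $1$ near $\overline{U'}$. Take $z\in U'$ and a holomorphic $f$ of norm one in $L^2(B_j,e^{-su_j})$. Then $|fe^{sg}|^2e^{-su_k}=|f|^2e^{-su_j}$. Solve $\overline\partial v=fe^{sg}\overline\partial\tau$ on $B_k$ with H\"ormander's estimate for the weight $su_k+2n\log|w-z|+|w|^2$. The pole of the weight forces $v(z)=0$. So $\tau fe^{sg}-v$ is holomorphic on $B_k$, equals $fe^{sg}$ at $z$, and has norm in $L^2(B_k,e^{-su_k})$ bounded independently of $s$, $z$ and $f$. Since $K_j(z)=\sup_f|f(z)|^2$, and likewise for $K_k$, this proves \eqref{comp}.

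\smallskip
\emph{Step 3: gluing.} Let $\tau_j$ be a cut-off function on $B_j'$ equal to $1$ on $B_j''$. Fix $\epsilon>0$ such that $(1+\delta)c\,\epsilon\,\ddb\tau_j\ge-\delta\omega$ for all $j$. By \eqref{loc}, the trace of $\omega$ with respect to $\chi+\ddb(\psi_j+\epsilon\tau_j)$ is at most $c'$. Now fix $s>2A/\epsilon$. Let $\psi(z)$ be the regularized maximum \cite[Ch.~I, Lemma 5.18]{De2}, with parameter $\epsilon/8$, of the numbers $\psi_j(z)+\epsilon\tau_j(z)$ for which $z\in B_j'$. By \eqref{comp}, the $j$-th number does not contribute near $\partial B_j'$. By convexity, $\tr_{\chi+\ddb\psi}\omega\le c'$ wherever $\psi$ is finite.

The sheaf $\mathcal I$ of holomorphic germs $f$ with $|f|^2e^{-s\varphi}$ locally integrable is coherent, and on $B_j$ it is generated by the orthonormal basis defining $K_j$ (Nadel; see \cite[Ch.~5]{De3}). By Hironaka's theorem there is a composition $\pi:Y\to X$ of blow-ups with smooth centers such that $\mathcal I\cdot\mathcal O_Y=\mathcal O_Y(-D)$, and the union of $D$ with the exceptional divisor has simple normal crossings. If $\sigma$ is a local equation of $D$, then $(K_j\circ\pi)/|\sigma|^2$ is smooth and positive. The regularized maximum commutes with the addition of a common term, so $\psi\circ\pi-s^{-1}\log|\sigma|^2$ is smooth. Hence
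\[
\pi^*(\chi+\ddb\psi)=\eta_0+\lambda[D]
\]
as currents, with $\lambda>0$ and $\eta_0$ smooth and closed. We have $\tr_{\eta_0}\pi^*\omega\le c'$ on a dense open set, and so $\pi^*\omega\le c'\eta_0$ everywhere.

Finally, there is a smooth closed form $\theta$, in the class of an effective exceptional real divisor, such that $\pi^*\omega-\theta$ is K\"ahler. For small $t>0$ the form
\[
\eta:=\eta_0-t\theta\ge(1-tc')\eta_0+t(\pi^*\omega-\theta)
\]
is K\"ahler and satisfies $\tr_\eta\pi^*\omega\le c'/(1-tc')\le C$.
\end{proof}

We turn to cohomology. The \emph{weight filtration} of a nef class $\alpha$ on $H:=H^*(X,\C)$ is
\[
W_\ell=W_\ell(\alpha):=\sum_{s\ge\max(0,-\ell)}\alpha^s\Ker\alpha^{\ell+2s+1},\qquad\ell\in\mathbb Z .
\]
Put $G_\ell:=W_\ell/W_{\ell-1}$ and $G=G(X):=\bigoplus G_\ell$. These spaces inherit the degree and the bidegree, which we write as superscripts. The Jordan form of $\alpha$ shows that $\alpha W_\ell\subset W_{\ell-2}$ and that $\alpha^\ell:G_\ell\to G_{-\ell}$ is bijective for $\ell\ge0$. For the Poincar\'e pairing we have $W_\ell^\perp=W_{-\ell-1}$, so $G_\ell^k$ and $G_{-\ell}^{2n-k}$ are dual.

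If $f:Z\to X$ is a holomorphic map of compact K\"ahler manifolds, we use on $Z$ the class $f^*\alpha$, still written $\alpha$. The maps $f^*$ and $f_*$ commute with $\alpha$, so they preserve each $W_\ell$ and act on $G_\ell$. If $f$ is a modification, then $f_*f^*$ is the identity, and $f^*$ is injective on $G(X)$.

We recall why the theory of degenerating Hodge structures applies here (see \cite[Sections 2 and 3]{Ca}). Put $S(x,y):=(-1)^{k(k-1)/2}\int_Xxy$ for $x$ of degree $k$, and $F^a:=\bigoplus_{q\le n-a}H^{p,q}(X)$. Real $(1,1)$-classes act as commuting nilpotent operators that are skew for $S$. If $\gamma$ is a $(1,1)$-class whose imaginary part is K\"ahler, then $e^\gamma F$ is a Hodge structure of weight $n$ on $H$, polarized by $S$. So any finite family of nef classes defines, with the filtration $e^{\ii[\omega]}F$, a nilpotent orbit. We use three known properties of nilpotent orbits.

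\begin{theorem}\label{orbit}
Let $\alpha_1,\dots,\alpha_m$ be nef classes, and let $W$ and $G$ be associated with $\alpha:=\alpha_1+\dots+\alpha_m$.
\begin{enumerate}
\item[\rm(a)] For a K\"ahler class $\eta$ and $b\ge0$, the map $\eta^b:G_\ell^{n-\ell-b}\to G_\ell^{n-\ell+b}$ is bijective.
\item[\rm(b)] Up to a shift, $W$ is the weight filtration of a mixed Hodge structure on $H$ for which each $\alpha_j$ is a morphism of type $(-1,-1)$. If $J$ is the Weil operator of the induced Hodge structures on $G$, then $S(Ju,\alpha^\ell\overline v)$ is a positive definite Hermitian form on $\Ker(\alpha^{\ell+1}:G_\ell\to G_{-\ell-2})$ for $\ell\ge0$.
\item[\rm(c)] Consider the complex $\mathcal K^r:=\bigoplus_{|I|=r}\Omega_IH$, whose differential is given by the maps $\alpha_j:\Omega_IH\to\Omega_{I\cup\{j\}}H$ with the Koszul signs. Every class in $H^r(\mathcal K)$ has a representative in $\bigoplus_{|I|=r}\Omega_IW_r$.
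\end{enumerate}
\end{theorem}

Part (a) is the theorem of Cattani and Kaplan on relative weight filtrations \cite[Th.~3.3]{CK}, applied to $\alpha$ and $\eta$; note that $W(\alpha+\eta)$ is the filtration by degree. Part (b) is the polarized limit mixed Hodge structure \cite{Sc,CK}. Part (c) is the purity theorem of Cattani, Kaplan and Schmid \cite[Cor.~1.13]{CKS} and of Kashiwara and Kawai \cite{KK}.

In the next two propositions, $\alpha$ acts by $G_\ell\to G_{\ell-2}$ and the other classes act by $G_\ell\to G_\ell$. For $x\in G_a$ with $a\ge0$ and any class $\Theta$, the number $\int x\overline x\alpha^a\Theta$ does not depend on the lift of $x$ to $W_a$. Part (a) below is well known; compare \cite{dCM2}, where a similar limit is used.

\begin{prop}\label{limit}
Let $\alpha$ be a nef class and $\eta$ a K\"ahler form on $X$. Let $a,b\ge0$ and $p+q=n-a-b$. Let $x\in G_a^{p,q}$ satisfy $\alpha^{a+1}x=0$ and $\eta^{b+1}x=0$.
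\begin{enumerate}
\item[\rm(a)] If $x\ne0$, then $\eps_{p,q}\int_Xx\overline x\alpha^a\eta^b>0$.
\item[\rm(b)] If $b\ge1$ and $\theta$ is a smooth closed semi-positive $(1,1)$-form with $\tr_\eta\theta\le C$, then
\[
b\,\eps_{p,q}\int_Xx\overline x\alpha^a\eta^{b-1}\theta\le C\,\eps_{p,q}\int_Xx\overline x\alpha^a\eta^b .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $N:=a+b$. Identify $H$ with $G$ by a real bigraded splitting of $W$. For $t>0$, let $D_t$ be multiplication by $t^\ell$ on $G_\ell$, and let $\chi_t$ be the K\"ahler class $t^{-2}\alpha+[\eta]$. As $t\to0$, the operator $L_t:=D_t^{-1}\chi_tD_t$ tends to the operator $L:=\alpha+\eta$ on $G$. Likewise $D_t^{-1}\theta D_t$ tends to the operator $\theta$ on $G$, and $\int D_tu\cdot D_tv$ tends to the duality pairing $\langle u,v\rangle$ on $G$.

The commuting operators $\alpha$ and $\eta$ have the Lefschetz property for the gradings of $\bigoplus G^k_\ell$ by $\ell$ and by $n-\ell-k$ respectively, the second by Theorem \ref{orbit}(a). Each preserves the other grading. They therefore extend to an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$, and the diagonal action shows that $L^r:G^{n-r}\to G^{n+r}$ is bijective for $r\ge0$. In particular $L^{N+1}:G^{p,q}\to G^{n-q+1,n-p+1}$ is onto. Its kernel $P$ is thus the limit of the kernels of $L_t^{N+1}$ on $G^{p,q}$.

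The classical Hodge--Riemann relations for $\chi_t$ show that $\eps_{p,q}\langle L^Nu,\overline v\rangle$ is positive semi-definite on $P$. It is non-degenerate there by the Lefschetz decomposition for $L$, hence positive definite. Since $x\in P$ and $\langle L^Nx,\overline x\rangle=\binom Na\int x\overline x\alpha^a\eta^b$, we get (a).

For (b), let $\chi$ be any K\"ahler form, $\Lambda$ the adjoint of multiplication by $\chi$, and $u$ a $(p,q)$-form with $\Lambda u=0$. Weil's formula for the Hodge star of $\overline u$ and of $\chi\wedge\overline u$ (see \cite[Ch.~V]{We}) gives
\begin{align*}
\eps_{p,q}\,u\wedge\overline u\wedge\chi^N&=N!\,|u|^2\,dV_\chi,\\
N\eps_{p,q}\,u\wedge\overline u\wedge\chi^{N-1}\wedge\theta&=N!\,(\theta\wedge u,\chi\wedge u)\,dV_\chi=N!\,([\Lambda,\theta]u,u)\,dV_\chi .
\end{align*}
Let $\theta_j\ge0$ be the eigenvalues of $\theta$ with respect to $\chi$. In a diagonalizing frame, $[\Lambda,\theta]$ multiplies $dz_I\wedge d\overline z_{I'}$ by
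\[
\sum_{j=1}^n\theta_j-\sum_{j\in I}\theta_j-\sum_{j\in I'}\theta_j\le\tr_\chi\theta .
\]
Since $\alpha$ is nef, for every $0<\delta<1$ the class $\chi_t$ contains a K\"ahler form $\chi\ge(1-\delta)\eta$. For this form $\tr_\chi\theta\le C/(1-\delta)$. We apply the above to harmonic representatives, integrate, and let $\delta\to0$. For every $\chi_t$-primitive class $y$ of bidegree $(p,q)$ we obtain
\[
N\eps_{p,q}\int y\overline y\chi_t^{N-1}\theta\le C\eps_{p,q}\int y\overline y\chi_t^N .
\]
Take $y=D_tx_t$, where $L_t^{N+1}x_t=0$ and $x_t\to x$. In the limit,
\[
N\binom{N-1}{a}\eps_{p,q}\int x\overline x\alpha^a\eta^{b-1}\theta\le C\binom Na\eps_{p,q}\int x\overline x\alpha^a\eta^b .
\]
This is (b), because $N\binom{N-1}a=b\binom Na$.
\end{proof}

\begin{prop}\label{key}
Let $\alpha$ be a nef class on $X$, with $n\ge1$. There are finitely many holomorphic maps $E_r\to X$, from compact K\"ahler manifolds of dimension $n-1$, such that the pull-back
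\[
G_\ell^k(X)\longrightarrow\bigoplus_rG_\ell^k(E_r)
\]
is injective whenever $k+\ell>2n-\nd(\alpha)$.
\end{prop}

\begin{proof}
Put $d:=\nd(\alpha)$ and fix a K\"ahler form $\omega$. As $t\to\infty$,
\[
\frac{n\int\omega\,(t\alpha+\omega)^{n-1}}{\int(t\alpha+\omega)^n}\longrightarrow n\binom{n-1}d\Big/\binom nd=n-d .
\]
Fix $t$ large and apply Proposition \ref{trace} to a K\"ahler form in $t\alpha+[\omega]$. With $\theta:=\pi^*\omega$, we get on $Y$
\begin{equation}\label{classes}
[\theta]=[\eta]-t\alpha+\sum\lambda_r[E_r],\qquad\tr_\eta\theta\le n-d+\tfrac12 .
\end{equation}
Since $\pi^*$ is injective on $G(X)$, it suffices to prove the assertion for $G(Y)$.

The kernel of $G(Y)\to\bigoplus G(E_r)$ is compatible with the weight and the bidegree, and it is stable under $\alpha$ and $\eta$. Suppose that it contains some $y\ne0$ of pure bidegree in $G^k_\ell(Y)$, with $k+\ell>2n-d$. Multiplication by $\alpha$ preserves $k+\ell$, and multiplication by $\eta$ increases it. So we may assume that $\alpha y=\eta y=0$. As $\alpha$ is injective on $G_\ell$ for $\ell\ge1$, we have $a:=-\ell\ge0$. Write $k=n+a+b$. Then
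\begin{equation}\label{blarge}
b\ge n-d+1 .
\end{equation}

By Theorem \ref{orbit}(a), $y=\alpha^a\eta^bx$ for some $x\in G_a^{p,q}(Y)$ with $p+q=n-a-b$. The operator $\eta^b$ is injective on $G_{-a-2}^{n+a+2-b}$, so $\alpha y=0$ gives $\alpha^{a+1}x=0$. The operator $\alpha^a$ is injective on $G_a$, so $\eta y=0$ gives $\eta^{b+1}x=0$. By Proposition \ref{limit}(a),
\[
M:=\eps_{p,q}\int_Yx\overline x\alpha^a\eta^b>0 .
\]

Let $x_r\in G_a^{p,q}(E_r)$ be the restriction of $x$. Then $\alpha^{a+1}x_r=0$. Since $y$ restricts to zero, $\alpha^a\eta^bx_r=0$, and hence $\eta^bx_r=0$. So Proposition \ref{limit}(a) applies on $E_r$ with the exponents $(a,b-1)$, and gives
\[
\eps_{p,q}\int_{E_r}x\overline x\alpha^a\eta^{b-1}\ge0 .
\]
Moreover $\int_Yx\overline x\alpha^{a+1}\eta^{b-1}=0$, because $W_{-a-2}$ is orthogonal to $W_a$. Using \eqref{classes} and then Proposition \ref{limit}(b), we find
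\[
bM\le b\,\eps_{p,q}\int_Yx\overline x\alpha^a\eta^{b-1}\theta\le\big(n-d+\tfrac12\big)M .
\]
This contradicts \eqref{blarge}.
\end{proof}

\begin{prop}\label{support}
Let $\alpha$ be a nef class on $X$. For all $k$ and $\ell$,
\[
G_\ell^k(X)=\sum_V(\nu_V)_*G_\ell^{k-2c}(\widetilde V),
\]
where $V$ runs over the subvarieties of codimension $c\le k/2$ with $\nd(\nu_V^*\alpha)\le k+\ell-2c$.
\end{prop}

\begin{proof}
By duality, we must show that every non-zero $y\in G_{-\ell}^{2n-k}(X)$ has a non-zero pull-back to one of these $\widetilde V$. Consider the holomorphic maps $f:Z\to X$, with $Z$ compact K\"ahler, such that $f^*y\ne0$ in $G(Z)$. The identity is one of them. Choose $f$ so that $V:=f(Z)$ has the smallest dimension. After a K\"ahler modification of $Z$, which keeps $f^*y\neq0$, the map $f$ factors through $\widetilde V$. Hence $\nu_V^*y\ne0$. In particular $2n-k\le2\dim V$, that is, $c\le k/2$.

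The remaining condition reads $2n-k-\ell\le2\dim V-\nd(\nu_V^*\alpha)$. If $V$ is a point, then $\nu_V^*y\ne0$ forces $k=2n$ and $\ell=0$, so it holds. If $\dim V\ge1$ and it fails, Proposition \ref{key} gives a map $E\to\widetilde V$ with $\dim E<\dim V$ under which $\nu_V^*y$ has a non-zero pull-back. This contradicts the choice of $f$.
\end{proof}

\section{Proof of the main results}

A product of $[V]$ with nef classes is the class of a positive closed current. It therefore vanishes if and only if its integral against the complementary power of a K\"ahler class $\omega$ vanishes. We use this remark twice.

\medskip
\noindent{\bf Proof of Theorem C.}
The right side is contained in the left by the projection formula. We prove the other inclusion. Put $k:=p+q$.

\smallskip
\emph{Step 1: reduction to the sums $\alpha_I$.} We claim that, in $H=H^*(X,\C)$,
\begin{equation}\label{decouple}
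\Ker\Omega=\sum_{I\ne\varnothing}\big(\Ker\Omega_I\cap W_{|I|-1}(\alpha_I)\big).
\end{equation}
This is a variant of the reductions in \cite{LZ,Hu}. Let $\Omega_{\hat\jmath}$ be the product of the $\alpha_i$ with $i\neq j$, and put $R:=\sum_j\Ker\Omega_{\hat\jmath}$. The map
\[
\mathcal K^{m-1}\longrightarrow H/R,\qquad(\Omega_{\hat\jmath}\,x_j)_j\longmapsto\sum_j(-1)^{j-1}x_j,
\]
is well defined. It vanishes on coboundaries, by the cancellation of signs that makes $\mathcal K$ a complex. If $\Omega x=0$, then $(\Omega_{\hat1}x,0,\dots,0)$ is a cocycle, and its image is the class of $x$. Theorem \ref{orbit}(c) gives $x\in R+W_{m-1}(\alpha_1+\dots+\alpha_m)$. Since $R\subset\Ker\Omega$, \eqref{decouple} follows by induction on $m$.

\smallskip
\emph{Step 2: choice of the subvarieties.} All the spaces in \eqref{decouple} are graded. So we fix $I\neq\varnothing$, use the weight filtration of $\alpha:=\alpha_I$, and consider $x\in W_{|I|-1}$ of degree $k$ with $\Omega_Ix=0$. By Proposition \ref{support} there are finitely many subvarieties $V$, of codimensions $c\le k/2$, with
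\begin{equation}\label{bad}
\alpha_I^{\,|I|+k-2c}\,[V]=0
\end{equation}
and with the following property. Put $H':=\bigoplus H^*(\widetilde V,\C)$, $G':=\bigoplus G(\widetilde V)$ and $g:=\sum(\nu_V)_*$. Then $g(G'_\ell)$ contains $G_\ell^k(X)$ for all $\ell\le|I|-1$. Expanding \eqref{bad} and using the remark above, we get $\Omega_I\alpha_j^{k-2c}[V]=0$ for $j\in I$. So each of these $V$ violates \eqref{cond}.

\smallskip
\emph{Step 3: a splitting.} By Theorem \ref{orbit}(b), each $\alpha_j$ with $j\in I$ induces maps $G'_\ell\to G'_{\ell-2}$, and likewise on $G(X)$. These commute with $g$. We show that $K:=\Ker(g:G'\to G(X))$ has a complement stable under them. This is the usual semisimplicity argument for polarized Lefschetz modules (compare \cite{AHL}).

Using the Lefschetz decomposition for $\alpha$, define an automorphism $\sigma$ of $G'$, and of $G(X)$, by
\[
\sigma(\alpha^su):=(-1)^s\alpha^{\ell-s}u\qquad\text{for $u$ of weight $\ell$ with }\alpha^{\ell+1}u=0,\quad 0\le s\le\ell .
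\]
It commutes with $g$, so $\sigma K=K$. Equip $G'$ with the direct sums of the forms $S$ and of the Weil operators $J$. By Theorem \ref{orbit}(b), $S(Ju,\overline{\sigma v})$ is a positive definite Hermitian form on $G'$, for which the $G'_\ell$ are orthogonal. The orthogonal complement of $K$ is
\[
K'=\{u\in G':\ S(Ju,\overline v)=0\ \text{ for all }v\in K\}.
\]
Each $\alpha_j$ with $j\in I$ is real, is skew for $S$, commutes with $J$ and preserves $K$. Hence it preserves $K'$.

\smallskip
\emph{Step 4: lifting.} Suppose that $x\in W_\ell$ with $\ell\le|I|-1$. Its class in $G_\ell(X)$ is $g(u)$ for some $u\in K'\cap G'_\ell$. Then $\Omega_Iu$ lies in $K\cap K'$, so it vanishes in $G'_{\ell-2|I|}$. Morphisms of mixed Hodge structures are strict for the weight filtration. Therefore $u$ has a lift $x'\in W_\ell H'$ with $\Omega_Ix'=0$. We may keep only the components of $x'$ in the spaces $H^{k-2c}(\widetilde V,\C)$. Then $x-g(x')$ has degree $k$, lies in $W_{\ell-1}$ and is killed by $\Omega_I$. Repeating this, we obtain
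\[
x\in\sum_V(\nu_V)_*\Ker\big(\nu_V^*\Omega\,|\,H^{k-2c}(\widetilde V,\C)\big).
\]
Now take components of bidegree $(p,q)$. Since $(\nu_V)_*$ has bidegree $(c,c)$, only the $V$ with $c\le\min(p,q)$ contribute, and these are degenerate. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem B.}
The first assertion is trivial if $m=0$. If $m\ge1$, no subvariety is degenerate, so $\Omega$ is injective on $H^{p,q}(X)$ by Theorem C. The source and the target have the same dimension.

Assume now that \eqref{cond} holds for all $j\le m+1$. We claim that, for $V$ of codimension $c\le\min(p,q)$ and $e:=p+q-2c$,
\begin{equation}\label{mixed}
\Omega\,\alpha_i^s\,\alpha_j^{e-s}\,[V]\ne0\qquad(1\le i,j\le m+1,\quad0\le s\le e).
\end{equation}
Put $t_s:=\int_V\Omega\alpha_i^s\alpha_j^{e-s}\omega^c$. By the Khovanskii--Teissier inequalities for K\"ahler classes on $\widetilde V$, the sequence $(t_s)$ is a limit of positive log-concave sequences. Hence $t_s^{\,e}\ge t_0^{\,e-s}t_e^{\,s}$. As $t_0$ and $t_e$ are positive, \eqref{mixed} follows.

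If $p=0$ or $q=0$, then $P^{p,q}(\Omega,\alpha_{m+1})=H^{p,q}(X)$ and there is nothing to prove. Otherwise, by \eqref{mixed}, the first assertion applies to $\alpha_1,\dots,\alpha_m,\alpha_{m+1},\alpha_{m+1}$ in bidegree $(p-1,q-1)$. So
\begin{equation}\label{lower}
\Omega\alpha_{m+1}^2:\ H^{p-1,q-1}(X)\longrightarrow H^{n-q+1,n-p+1}(X)
\end{equation}
is bijective. For $x\in H^{p,q}(X)$ there is thus a unique $y\in H^{p-1,q-1}(X)$ with $\Omega\alpha_{m+1}(x-\alpha_{m+1}y)=0$. This is the decomposition. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem A.}
Assume (a) and put $P:=P^{p,q}(\Omega,\alpha_{m+1})$. By \eqref{lower}, the map $\Omega\alpha_{m+1}:H^{p,q}(X)\to H^{n-q+1,n-p+1}(X)$ is onto. Hence $P$ is the limit, as $t\to0^+$, of the primitive spaces of the K\"ahler classes $\alpha_j+t\omega$. By Theorem \ref{DN}, $Q$ is positive semi-definite on $P$. By Theorem B and Poincar\'e duality, $Q$ is non-degenerate on $H^{p,q}(X)$. The decomposition in Theorem B is $Q$-orthogonal, so $Q$ is non-degenerate on $P$. It is therefore positive definite there.

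Now let $j,p',q'$ be as in (b). Consider the classes $\alpha_1,\dots,\alpha_m$ followed by $p+q-p'-q'+1$ copies of $\alpha_j$. By \eqref{mixed} they satisfy (a) in bidegree $(p',q')$. Applying the previous paragraph to them gives (b).

Conversely, suppose that \eqref{cond} fails for $j$ and $V$. In bidegree $(c,c)$, the non-zero class $[V]$ is primitive and isotropic for the pair $(\Omega\alpha_j^{p+q-2c},\alpha_j)$. So (b) fails. \hfill$\square$

\section{Two conjectures in bidegree $(1,1)$}

In this section $p=q=1$ and $m=n-2\ge1$, and kernels are taken in $H^{1,1}(X,\R)$. Let $\mathcal E$ be the real span of the classes of the prime divisors $D$ with $\Omega[D]=0$. The following statement was conjectured by Hu and Xiao \cite{HX2}, following \cite{SvH}.

\begin{cor}\label{super}
Let $\alpha_1,\dots,\alpha_{n-2}$ be nef classes on a compact K\"ahler manifold of dimension $n$, with $\nd(\alpha_I)\ge|I|+2$ for all $I\ne\varnothing$. Then $\Ker\Omega=\mathcal E$.
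\end{cor}

\begin{proof}
The proof of Theorem C uses only subvarieties that satisfy \eqref{bad} for some $I$, here with $k=2$. The hypothesis excludes $V=X$. The others are prime divisors $D$ with $\Omega[D]=0$, and each contributes the multiples of $[D]$.
\end{proof}

For arbitrary nef classes, let $\mathcal D$ be the span of the classes $\mu_*(a-b)$, where $\mu:Y\to X$ is a K\"ahler modification and $a,b$ are nef classes on $Y$ with
\begin{equation}\label{pair}
\mu^*\Omega\cdot ab=0,\qquad\mu^*\Omega\cdot(a-b)=0 .
\end{equation}
Hu and Xiao \cite{HX2} conjectured that $\Ker\Omega=\mathcal E+\mathcal D$ always holds.

\begin{prop}
There are a projective threefold $X$ and a non-zero semiample class $\Omega=\alpha_1$ such that $\Ker\Omega\ne\mathcal E+\mathcal D$.
\end{prop}

\begin{proof}
Let $E$ be an elliptic curve and let $A\subset E^3$ be the kernel of the sum map. The symmetric group $\Gamma=\mathfrak S_3$ acts on $A$, and $H^{1,0}(A)$ is an irreducible representation. Let $C\to C_0$ be a connected unramified Galois cover, with group $\Gamma$, of a curve of genus two. Put $X:=(C\times A)/\Gamma$, and let $\Omega$ be the class of a fibre of $X\to C_0$. By the K\"unneth formula and Schur's lemma,
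\[
H^{1,1}(X,\R)=\R\Omega\oplus\R h\oplus M .
\]
Here $h$ is an invariant K\"ahler class of $A$, and $M$ consists of the invariant real $(1,1)$-classes in $H^1(C)\otimes H^1(A)$. By the Chevalley--Weil formula, $H^{1,0}(C)$ contains the regular representation, so $M\neq0$. We have $\Ker\Omega=\R\Omega\oplus M$. The prime divisors killed by $\Omega$ are the fibres, so $\mathcal E=\R\Omega$. It remains to show that $\mathcal D\subset\R\Omega$.

Let $a,b$ satisfy \eqref{pair}; we omit $\mu^*$ from the notation. Put $\gamma:=a+b$ and $z:=a-b$. If $\Omega\gamma=0$, then $\Omega a=\Omega b=0$, and the Hodge index theorem shows that $a$ and $b$ are multiples of $\Omega$. Assume that $\Omega\gamma\ne0$. The form $B(u,v):=\int_Y\gamma uv$ on $H^{1,1}(Y,\R)$ has at most one positive eigenvalue, since $\gamma$ is nef. The class $\Omega$ is isotropic and is not in the kernel of $B$. Hence $B$ is negative semi-definite on $\Omega^\perp$. By \eqref{pair}, both $\gamma$ and $z$ lie in $\Omega^\perp$. So $\gamma^3=0$, all cubic monomials in $a$ and $b$ vanish, and $B(z,z)=0$. It follows that $B(z,v)=0$ for all $v\in\Omega^\perp$.

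Since $\Omega z=0$, we can write $z=t\Omega+x+[D]$, with $x\in M$ and $D$ a $\mu$-exceptional real divisor such that $\Omega[D]=0$. A general fibre $F$ of $Y\to C_0$ is a blow-up of $A$. On it $D$ restricts to an exceptional divisor of square zero, which must be zero. So every component of $D$ lies in a fibre. As $x$ vanishes on the fibres of $X\to C_0$, we get $x[D]=0$. Again by Schur's lemma, $x^2=\lambda\Omega h$ for some real $\lambda$. Since $x\in\Omega^\perp$,
\[
0=B(z,x)=\int_Y\gamma x^2=\lambda\int_F\gamma h .
\]
On $F$, the class $\gamma$ is nef and non-zero, and $h$ is nef with $h^2>0$. The last integral is therefore positive, by the Hodge index theorem. Hence $x^2=0$. But $x$ is primitive for the K\"ahler class $\Omega+h$ of $X$, so $x=0$. Thus $\mu_*z\in\R\Omega$.
\end{proof}

In this example $\nd(\alpha_1)=1$. We do not know whether $\Ker\Omega=\mathcal E+\mathcal D$ holds under the intermediate assumption that $\nd(\alpha_I)\ge|I|+1$ for all $I\neq\varnothing$.

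\end{document}
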